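\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\rk}{\textup{rk}}
\newcommand{\rd}{\textup{rd}}
\newcommand{\Cl}{\textup{Cl}}
\newcommand{\disc}{\textup{disc}}

\begin{document}

\title[Class groups in small discriminant]{Class groups of prescribed $\ell$-rank in number fields of small discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
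For fixed $\rho$ and every integer $m\geq 2$, we construct a CM field whose ideal class group contains $(\bZ/m\bZ)^\rho$ and whose discriminant is at most $\exp(O((\log m)^{3\rho+25}))$. For prime $m$, the bounds given by ramification and by the constructions descending from Nagell's theorem are exponential in $m$. Our bound is optimal apart from the power of $\log m$. We also prove that for every prime $\ell$ there is a number field of root discriminant less than $1059$ whose $\ell$-class field tower is infinite.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

For a number field $K$ and a prime $\ell$, let $\rk_\ell\,\Cl(K)$ be the dimension of $\Cl(K)\otimes\bF_\ell$, and let $D_K$ be the absolute value of the discriminant. This paper asks how small $D_K$ can be if $\rk_\ell\,\Cl(K)$ is to be positive, or at least some given $\rho$, when $\ell$ is large.

Lower bounds on $\rk_\ell\,\Cl(K)$ come from two main sources. The first is ramification. Genus theory was extended to non-Galois fields by Roquette and Zassenhaus \cite{RZ} and by Connell and Sussman \cite{CS}, and recently Martin \cite{Martin} showed that for many Galois groups a prime contributes as soon as one of its ramification indices is divisible by $\ell$. All such bounds need a ramification index divisible by $\ell$. This forces $[K:\bQ]\geq\ell$, and hence $\log D_K\gg\ell$ by Minkowski's bound.

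The second source is Diophantine. It begins with Nagell's theorem that every integer divides the class number of infinitely many imaginary quadratic fields \cite{Nagell}. See \cite{Yamamoto} for real quadratic fields, \cite{AI} for arbitrary degree, \cite{Levin} for a geometric approach, and \cite{GL} for a survey. The following result is representative.

\begin{theorem}[Nakano \cite{Nakano}]
For every $m\geq2$ and every signature $(r_1,r_2)$ of degree at least $2$, there are infinitely many number fields of that signature whose class group contains $(\bZ/m\bZ)^{r_2+1}$.
\end{theorem}

These constructions arrange for the norm of an element to be an $m^\text{th}$ power, as in $\bQ(\sqrt{1-4y^m})$. So the discriminant bounds they give are again exponential in $m$. In the other direction, class numbers are bounded by a fixed power of $D_K$, which only shows that $\log D_K\gg\log m$ is necessary. The Cohen--Lenstra heuristics suggest that this lower bound is the truth, but we know of no earlier upper bound of the form $\log D_K\leq m^{o(1)}$ valid for all primes $m$. Our main result reduces the gap to a power of $\log m$.

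\begin{theorem}\label{thm:main}
Let $\rho\geq1$. For every integer $m\geq2$ there is a CM field $K$ such that $\Cl(K)$ has a subgroup isomorphic to $(\bZ/m\bZ)^\rho$, with
$$[K:\bQ]\ll_\rho(\log m)^{3\rho+4}\qquad\text{and}\qquad\log D_K\ll_\rho(\log m)^{3\rho+25}.$$
\end{theorem}

We record two immediate consequences. The first is the case $\rho=1$.

\begin{corollary}
There is an absolute constant $\kappa>0$ such that for large $X$, every positive integer up to $\exp(\kappa(\log X)^{1/28})$ is the order of an ideal class in some number field with $D_K\leq X$.
\end{corollary}

The second shows that for large $\ell$, the smallest fields of a given $\ell$-rank owe none of that rank to ramification.

\begin{corollary}
Fix $\rho\geq 1$, and let $K$ have the least discriminant among all number fields with $\rk_\ell\,\Cl(K)\geq\rho$. Then $\log\log D_K\asymp_\rho\log\log\ell$ as $\ell\to\infty$. In particular, for large $\ell$ the degree of the normal closure of $K$ is prime to $\ell$.
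\end{corollary}

The fields in Theorem~\ref{thm:main} are built from the following piecewise linear data.

\begin{definition}\label{def:profile}
A \emph{profile} is a function on $[0,\infty)$ of the form
$$T(y)=r+\sum_{j=1}^n\max(y,u_j),$$
where $n\geq3$, $r\geq2$, and $u_1,\dots,u_n\geq1$ are integers. We call $n$ its \emph{slope}. We say $T$ is \emph{$m$-admissible} if $m$ divides the numerator of the rational number
$$I(T)=\int_0^\infty\frac{dy}{T(y)^2}.$$
\end{definition}

For example, $r=2$ and $(u_1,u_2,u_3)=(1,2,3)$ give $I(T)=443/6336$. The next theorem then produces a CM field of degree at most $12$ with class number divisible by $443$, without raising any parameter to the power $443$. It is proved in Section~\ref{sec:2}.

\begin{theorem}\label{thm:criterion}
Let $m\geq2$ and $\rho\geq1$, and set $m'=m/\gcd(2,m)$. If $T$ is an $m$-admissible profile of slope $n$, then there is a CM field $K$ of degree at most $\varphi(n)(2n)^\rho$ such that $\Cl(K)$ contains $(\bZ/m'\bZ)^\rho$ and
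$$\log D_K\ll_\rho n^{\rho+1}\,T(0)\log T(0)\log m.$$
\end{theorem}

The gain comes from the fact that $I(T)$ is a sum of many fractions with unrelated denominators, so its numerator can be far larger than $n$ and $T(0)$. In the appendix we show that the numerator can also be controlled: every $m$ has an admissible profile with $n$ and $T(0)$ bounded by powers of $\log m$ (Theorem~\ref{thm:profiles}).

Several ingredients have precedents. Obtaining ideal classes by specializing a function with a highly divisible divisor is the method of \cite{Levin,GL}. Obtaining a class of large order from several short relations, rather than one long one, is how Flynn \cite{Flynn} and Lepr\'evost \cite{Leprevost} construct torsion points on hyperelliptic Jacobians, with orders at most quadratic in the genus. Testing independence at auxiliary primes follows \cite{Yamamoto,Nakano}. What is needed here in addition is a system of arbitrarily many relations that can be realized in a CM field. The CM condition is essential to our argument, since it prevents units from absorbing the classes we construct.

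Section~\ref{sec:3} turns to class field towers, where the natural measure of size is the root discriminant $\rd(K)=D_K^{1/[K:\bQ]}$. Golod and Shafarevich \cite{GS} proved that for every $\ell$ some number field has an infinite $\ell$-class field tower. For $\ell=2$, small examples are due to Martinet \cite{Martinet}, Hajir and Maire \cite{HM}, and Hajir, Maire, and Ramakrishna \cite{HMR}. For odd $\ell$ see \cite{Leshin} and \cite{LX}; the latter reports root discriminants $776.7$, $1196.2$, and $1608.8$ for $\ell=3$, $5$, and $7$. In those constructions the root discriminant grows with $\ell$. We show that it need not.

\begin{theorem}\label{thm:tower}
For every finite set of primes, there is a number field $K$ with $\rd(K)<1059$ whose $\ell$-class field tower is infinite for each $\ell$ in the set.
\end{theorem}

We do not reach the polynomial bound $D_K\leq m^{O_\rho(1)}$ suggested by the heuristics, and we have not tried to optimize the exponents in Theorem~\ref{thm:main}. Note also that our degrees grow with $m$ and $\rho$, so nothing is claimed about ranks in a fixed degree.

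\section{Proofs of Theorems \ref{thm:main} and \ref{thm:criterion}}\label{sec:2}

Fix an $m$-admissible profile $T$ as in Definition~\ref{def:profile}. On an interval $[y,y']$ where $T$ is linear, the integral of $T^{-2}$ is $(y'-y)/(T(y)T(y'))$. For $y\geq\max_ju_j$, the integral over $[y,\infty)$ is $1/(nT(y))$. So $I(T)$ and the numbers $w_j$ below are indeed rational.

\begin{notation}
Let $U=u_1+\cdots+u_n$, so that $T(0)=r+U$. Set
$$w(y)=\int_0^y\frac{dz}{T(z)^2},\qquad w_0=\frac1{T(0)},\qquad w_j=w(u_j)\quad(1\leq j\leq n).$$
Let $L$ be the least common denominator of $w_0,\dots,w_n$, let $W_j=Lw_j$, and let $W=W_0+\cdots+W_n$. Let $\zeta$ be a primitive $n^\text{th}$ root of unity and $k=\bQ(\zeta)$. Finally, define
\begin{align*}
\Psi(x,t)&=\prod_{j=1}^n\big(t^{u_j}+t^{-u_j}-\zeta^jx-\zeta^{-j}x^{-1}\big),\\
B(x,t)&=x^{W_0}\prod_{j=1}^n\left(\frac{1-\zeta^jt^{u_j}x}{1-\zeta^{-j}t^{u_j}x^{-1}}\right)^{W_j}.
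\end{align*}
\end{notation}

Our fields will be generated over $k$ by points on level sets of $\Psi$. We show that the value of $B$ at such a point generates the $W^\text{th}$ power of an ideal, and then use auxiliary primes to show that this ideal has large order. The exponents $W_j$ are chosen for the sake of the following identity.

\begin{lemma}\label{lem:identity}
For all $y\geq0$,
\begin{equation}\label{eq:identity}
T(y)w(y)=w_0y+\sum_{j=1}^nw_j\max(0,y-u_j).
\end{equation}
Moreover $m\mid W$, and no prime divisor of $m$ divides all of $W_1,\dots,W_n$.
\end{lemma}

\begin{proof}
Away from the $u_j$ we have $T''=0$. Hence $(Tw)'=T'w+1/T$ and $(Tw)''=T'/T^2-T'/T^2=0$. So $Tw$ is continuous and piecewise linear, vanishes at $0$, and has initial slope $w_0$. At a point $u$, the slope $T'$ jumps by the number of $j$ with $u_j=u$, so the slope of $Tw$ jumps by $w(u)$ times that number. This proves (\ref{eq:identity}).

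Letting $y\to\infty$ in $(Tw)'=T'w+1/T$ gives $w_0+\cdots+w_n=nI(T)$. Thus the integer $W$ equals $LnI(T)$, so it is a multiple of the numerator of $I(T)$, and therefore of $m$. If a prime divisor $\ell$ of $m$ divided $W_1,\dots,W_n$, it would also divide $W_0$, and hence $L=T(0)W_0$. Then $L/\ell$ would be a smaller common denominator.
\end{proof}

Call a triple $(a,b,c)$ of pairwise coprime positive integers \emph{suitable} if
$$1<\frac ab\leq1+\frac1{2n^2T(0)}\qquad\text{and}\qquad(ab)^r\leq c<2(ab)^r.$$
Given such a triple, set $t=a/b$ and consider the equation
\begin{equation}\label{eq:main}
c\,\Psi(x,t)=(ab)^r.
\end{equation}

\begin{lemma}\label{lem:cm}
Let $(a,b,c)$ be suitable and let $\theta$ be any root of \textup{(\ref{eq:main})}. Then $k(\theta)$ is a CM field of degree at most $2n$ over $k$, in which $\bar\theta=\theta^{-1}$. Furthermore,
$$\log D_{k(\theta)}\ll n^2T(0)\log(ab).$$
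\end{lemma}

\begin{proof}
Fix any complex embedding of $k$. For $|x|=1$ we have
$$\Psi(x,t)=\prod_{j=1}^n\big(\varepsilon_j+|1-\zeta^jx|^2\big),\qquad\varepsilon_j=2\cosh(u_j\log t)-2.$$
Since $0<u_j\log t\leq1/(2n^2)$, we have $0<\varepsilon_j\leq1/(2n^4)$.

If $x^n=-1$, then $\Psi(x,t)\geq|1-x^n|^2=4$. If $x^n=1$, then one factor of $\Psi(x,t)$ is some $\varepsilon_j$. In each of the other factors $|1-\zeta^jx|\geq4/n$, and the product of these $n-1$ absolute values is $n$. Hence
$$\Psi(x,t)\leq\frac1{2n^4}\cdot n^2\Big(1+\frac1{32n^2}\Big)^{n-1}<\frac12.$$
As $1/2<(ab)^r/c\leq1$, the real function $c\Psi(x,t)-(ab)^r$ alternates in sign at the $2n^\text{th}$ roots of unity. It therefore has $2n$ distinct zeros on the unit circle. These are all the roots of
$$f(x)=(ab)^Ux^n\big(c\Psi(x,t)-(ab)^r\big),$$
a polynomial of degree $2n$ with coefficients in $\bZ[\zeta]$. So in every complex embedding of $k(\theta)$, complex conjugation inverts both $\zeta$ and $\theta$. It thus induces a single automorphism of $k(\theta)$, which is nontrivial because $n\geq3$. Hence $k(\theta)$ is CM.

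In every embedding, the leading coefficient of $f$ has absolute value $H=c(ab)^U<2(ab)^{T(0)}$. Since the roots lie on the unit circle, $|\disc f|\leq(2^nH)^{4n}$. The algebra $k[x]/(f)$ contains an $\cO_k$-order of discriminant $\disc f$, namely the ring of the associated binary form \cite{BM,Wood}. So the relative discriminant of $k(\theta)/k$ divides $\disc f$. Using $D_k\leq n^n$ and $n<T(0)$, we obtain
\[\log D_{k(\theta)}\leq2n^2\log n+4n^2\log(2^nH)\ll n^2T(0)\log(ab).\qedhere\]
\end{proof}

\begin{lemma}\label{lem:power}
In the setting of Lemma~\ref{lem:cm}, let $\beta=B(\theta,t)$. Then $\beta\bar\beta=1$, and $(\beta)=\fa^W$ for some fractional ideal $\fa$ of $k(\theta)$.
\end{lemma}

\begin{proof}
Put $\alpha_j=1-\zeta^jt^{u_j}\theta$, so that $\bar\alpha_j=1-\zeta^{-j}t^{u_j}\theta^{-1}$. Then
\begin{equation}\label{eq:factor}
\prod_{j=1}^n\alpha_j\bar\alpha_j=t^U\Psi(\theta,t)=\frac{t^U(ab)^r}{c}\qquad\text{and}\qquad\beta=\theta^{W_0}\prod_{j=1}^n\Big(\frac{\alpha_j}{\bar\alpha_j}\Big)^{W_j}.
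\end{equation}
In particular $\beta$ is defined and $\beta\bar\beta=1$. Let $v$ be the normalized valuation at a finite prime of $k(\theta)$. It suffices to prove that
$$v(\beta)=\begin{cases}Wv(\theta)&\text{if }v(t)=0,\\0&\text{if }v(t)>0,\\2Wv(\theta)&\text{if }v(t)<0.\end{cases}$$
Replacing $v$ by its complex conjugate preserves $v(t)$ and changes the signs of $v(\beta)$ and $v(\theta)$. So we may assume $v(\theta)\leq0$.

First suppose $v(t)=0$, so that $v(ab)=0$. If $v(\theta)=0$, then the $\alpha_j$ and $\bar\alpha_j$ are integral at $v$, and their product has valuation $-v(c)\leq0$. Hence they are all units at $v$, and $v(\beta)=0$. If $v(\theta)<0$, then $v(\alpha_j)=v(\theta)$ and $v(\bar\alpha_j)=0$ for all $j$, which gives $v(\beta)=Wv(\theta)$.

Next suppose $\tau=v(t)>0$, so that $v(ab)=\tau$ and $v(c)=0$. Write $v(\theta)=-\tau y$ with $y\geq0$. Then $v(\bar\alpha_j)=0$ for all $j$, and
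$$v(\alpha_j)=-\tau\max(0,y-u_j)\qquad\text{whenever }u_j\neq y.$$
By (\ref{eq:factor}), the sum of all the $v(\alpha_j)$ is $\tau(r+U)$. It follows that
$$\sum_{j:\,u_j=y}v(\alpha_j)=\tau\Big(r+U+\sum_{j=1}^n\max(0,y-u_j)\Big)=\tau T(y).$$
Every index $j$ in the sum on the left has $W_j=Lw(y)$. Therefore
$$v(\beta)=L\tau\Big(-w_0y+w(y)T(y)-\sum_{j=1}^nw_j\max(0,y-u_j)\Big),$$
which vanishes by (\ref{eq:identity}).

Finally suppose $v(t)<0$. Equation (\ref{eq:main}) is unchanged when $a$ and $b$ are swapped, so the previous paragraph applies to $t^{-1}$ and gives $v(B(\theta,t^{-1}))=0$. We have $1-\zeta^jt^{-u_j}\theta=-\zeta^jt^{-u_j}\theta\,\bar\alpha_j$, and dividing this by its conjugate gives $\zeta^{2j}\theta^2\bar\alpha_j/\alpha_j$. Hence $\beta\cdot B(\theta,t^{-1})$ is a root of unity times $\theta^{2W}$, and $v(\beta)=2Wv(\theta)$.
\end{proof}

It remains to prevent $\fa$ from having small order. The next lemma supplies the local conditions that do this.

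\begin{lemma}\label{lem:residue}
Let $p\equiv1\pmod{mn}$ be a prime with $p>(6mn)^2$ and $p-1>2nT(0)$, and identify $\zeta$ with an element of order $n$ in $\bF_p^*$. There exist $x_0,t_0\in\bF_p^*$ with $t_0\neq1$ such that $\Psi$ and $\partial\Psi/\partial x$ are nonzero at $(x_0,t_0)$, and $B(x_0,t_0)$ is not an $\ell^\text{th}$ power for any prime $\ell\mid m$.
\end{lemma}

\begin{proof}
Let $t_0$ generate $\bF_p^*$. The zeros of $\Psi(x,t_0)$ are the $2n$ elements $\zeta^{-j}t_0^{\pm u_j}$, and these are distinct. Indeed, if two of them agree, then taking $n^\text{th}$ powers and using $p-1>2nT(0)$ shows that the exponents of $t_0$ agree, and then the indices $j$ agree as well.

Let $Z$ consist of $0$ and these $2n$ elements. The rational function $B(x,t_0)$ has no zeros or poles in $\overline{\bF}_p$ outside $Z$, and it has order $\mp W_j$ at $\zeta^{-j}t_0^{\pm u_j}$. By Lemma~\ref{lem:identity}, it is not a constant times an $\ell^\text{th}$ power for any prime $\ell\mid m$. So for every nontrivial character $\chi$ of $\bF_p^*$ of order dividing $m$, Weil's bound \cite[Theorem 5.41]{LN} gives
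$$\Big|\sum_{x\in\bF_p-Z}\chi(B(x,t_0))\Big|\leq2n\sqrt p.$$
The elements of $\bF_p^*$ that are not $\ell^\text{th}$ powers for any $\ell\mid m$ have indicator function
$$\prod_{\ell\mid m}\Big(1-\frac1\ell\sum_{\chi^\ell=1}\chi\Big)=\frac{\varphi(m)}{m}\prod_{\ell\mid m}\Big(1-\frac1{\ell-1}\sum_{\chi\text{ of order }\ell}\chi\Big).$$
When the last product is expanded, the absolute values of the coefficients sum to at most $m$. Hence the number of $x\in\bF_p-Z$ for which $B(x,t_0)$ has the required property is at least
$$\frac{\varphi(m)}m\big(p-2n-1-2mn\sqrt p\big)>\frac p{2m}>2n.$$
At most $2n$ of these are zeros of $x^{n+1}\partial\Psi/\partial x$, which is a polynomial of degree $2n$ because $p\nmid n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $e$ be the least integer with $2^{e-2}\geq(2n)^{\rho+1}$, and set $M=36n^2T(0)m^e$. By Linnik's theorem \cite{Linnik}, the least prime congruent to $1$ modulo an integer is bounded by a fixed power of that integer. Applying this to $M$, then $Mp_1$, and so on, we obtain distinct primes $p_1,\dots,p_\rho\equiv1\pmod M$ with
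\begin{equation}\label{eq:linnik}
\log p_i\ll_\rho\log M\ll_\rho\log T(0)\log m.
\end{equation}
For each $i$, fix an embedding $\iota_i:\overline\bQ\to\overline\bQ_{p_i}$. It maps $k$ into $\bQ_{p_i}$, and we use it to reduce $\zeta$ modulo $p_i$. Let $(x_i,s_i)$ be the pair $(x_0,t_0)$ provided by Lemma~\ref{lem:residue} for $p_i$, and choose $z_i\in\bF_{p_i}^*$ with $z_i^{2n}\neq1$. Note that
$$\Psi(x,1)=(1-x^n)(1-x^{-n}),$$
so $\Psi(z_i,1)\neq0$.

We now choose $\rho$ suitable triples. Let $\Pi=p_1\cdots p_\rho$ and $\Pi_i=\Pi/p_i$. Choose $b_i$ between $2n^2T(0)\Pi$ and $4n^2T(0)\Pi$ with
$$b_i\equiv1\pmod{\Pi_i}\qquad\text{and}\qquad(s_i-1)b_i\equiv\Pi_i\pmod{p_i}.$$
Set $a_i=b_i+\Pi_i$ and $t_i=a_i/b_i$. Then $a_i$ and $b_i$ are coprime to each other and to $\Pi$. Also $t_i\equiv s_i\pmod{p_i}$, and $t_i\equiv1\pmod{p_l}$ for $l\neq i$. Since $a_ib_i\Pi\leq(a_ib_i)^r$, there is an integer $c_i$ with $(a_ib_i)^r\leq c_i<2(a_ib_i)^r$ and $c_i\equiv1\pmod{a_ib_i}$ such that
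\begin{align*}
c_i\Psi(x_i,s_i)&\equiv(a_ib_i)^r\pmod{p_i},\\
c_i\Psi(z_l,1)&\equiv(a_ib_i)^r\pmod{p_l}\qquad(l\neq i).
\end{align*}
The triple $(a_i,b_i,c_i)$ is suitable. Modulo $p_i$, its equation (\ref{eq:main}) has the simple root $x_i$. Let $\theta_i$ be the root of (\ref{eq:main}) for which $\iota_i(\theta_i)\in\bZ_{p_i}$ is the Hensel lift of $x_i$. Let $\beta_i=B(\theta_i,t_i)$, and set
$$K=k(\theta_1,\dots,\theta_\rho).$$

By Lemma~\ref{lem:cm}, $K$ is a compositum of CM fields, so it is CM, and its degree is at most $\varphi(n)(2n)^\rho$. Its discriminant divides the product of the numbers $D_{k(\theta_i)}^{[K:k(\theta_i)]}$, where each exponent is at most $(2n)^{\rho-1}$. The required bound on $\log D_K$ now follows from Lemma~\ref{lem:cm} and (\ref{eq:linnik}).

Next we examine $K$ at $p_i$. For $l\neq i$, the equation of $\theta_l$ reduces modulo $p_i$ to $\Psi(x,1)=\Psi(z_i,1)$. This has $2n$ distinct roots in $\bF_{p_i}^*$, namely the solutions of $x^n=z_i^{\pm n}$. Hence $\iota_i(\theta_l)\in\bZ_{p_i}^*$. So $\iota_i(K)\subset\bQ_{p_i}$, and $\iota_i$ determines a prime of $K$ with residue field $\bF_{p_i}$.

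Let $\ell$ be a prime dividing $m'$. Put $q=\ell$ if $\ell$ is odd and $q=4$ if $\ell=2$, so that $q$ divides $m$, $W$, and $p_i-1$. Reduction at the prime just described has three properties.
\begin{enumerate}
\item The element $\beta_i$ reduces to $B(x_i,s_i)$, which is nonzero and not an $\ell^\text{th}$ power.
\item Every root of unity in $K$ reduces to a $q^\text{th}$ power. Indeed, if the $\ell$-part of its order is $\ell^\nu$, then $\ell^\nu\leq2[K:\bQ]\leq2^{e-2}$. So $\nu\leq e-2$, whereas $\ell^e$ divides $p_i-1$.
\item For $l\neq i$, the element $\beta_l$ reduces to a nonzero $q^\text{th}$ power. This follows from (2), because $B(x,1)$ is a root of unity in $k$ times $x^W$.
\end{enumerate}

By Lemma~\ref{lem:power} we have $\beta_i\cO_K=\fa_i^W$ for some fractional ideal $\fa_i$ of $K$. Consider the homomorphism
$$\phi:(\bZ/W\bZ)^\rho\to\Cl(K),\qquad(e_1,\dots,e_\rho)\mapsto\big[\fa_1^{e_1}\cdots\fa_\rho^{e_\rho}\big].$$
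We claim that $\ker\phi$ has no element of order $q$. Such an element would have the form $(e_1W/q,\dots,e_\rho W/q)$, with $\ell\nmid e_i$ for some $i$. We would then have $\prod_l\beta_l^{e_l}=\eta\gamma^q$ for some $\gamma\in K^*$ and some unit $\eta$. Dividing this equation by its complex conjugate gives
$$\prod_{l=1}^\rho\beta_l^{2e_l}=\frac\eta{\bar\eta}\Big(\frac\gamma{\bar\gamma}\Big)^q.$$
Since $K$ is CM, $\eta/\bar\eta$ is a root of unity. By (2) and (3), the reduction of $\beta_i^{2e_i}$ is a $q^\text{th}$ power in $\bF_{p_i}^*$. This group is cyclic of order divisible by $q$, so the reduction of $\beta_i$ is an $\ell^\text{th}$ power. That contradicts (1) and proves the claim.

Thus the $\ell$-part of $\ker\phi$ is trivial for each odd $\ell\mid m'$, and it is killed by $2$ when $\ell=2$ divides $m'$. As $m\mid W$, this shows that $\ker\phi\subseteq m'(\bZ/W\bZ)^\rho$. So the image of $\phi$ has $(\bZ/m'\bZ)^\rho$ as a quotient. A finite abelian group contains a copy of each of its quotients, which completes the proof.
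\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $m$ by a bounded multiple, we may assume that $m$ is large. Theorem~\ref{thm:profiles} provides a $2m$-admissible profile with $n\leq\Lambda^3$ and $T(0)\leq8\Lambda^{20}$, where $\Lambda\asymp\log m\,(\log\log m)^5$. Theorem~\ref{thm:criterion} then gives a CM field $K$ whose class group contains $(\bZ/m\bZ)^\rho$, with $[K:\bQ]\ll_\rho\Lambda^{3\rho+3}$ and
\[\log D_K\ll_\rho\Lambda^{3\rho+23}\log\Lambda\log m\ll\Lambda^{3\rho+24}\ll_\rho(\log m)^{3\rho+25}.\qedhere\]
\end{proof}

\section{Class field towers}\label{sec:3}

The proof of Theorem~\ref{thm:tower} also rests on the fact that the minus part of the unit group of a CM field is finite. As a result, a CM field of degree $2N$ needs only about $\sqrt N$ ramified primes to acquire an infinite pro-$\ell$ extension. These may all be chosen above a single rational prime $q$. If they make up a small enough share of the primes above $q$, their effect on the root discriminant is negligible, however large $q$ is. Allowing tame ramification at selected primes, and then bounding the inertia groups, are ideas from \cite{HM,HMR}.

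We use three known results.
\begin{enumerate}
\item[(a)] A pro-$\ell$ group with minimal number of generators $d\geq1$, and with a presentation on $d$ generators having at most $d^2/4$ relations, is infinite. This is the Golod--Shafarevich theorem in the form due to Gasch\"utz and Vinberg \cite[Chapter 7]{Koch}.
\item[(b)] Let $E$ be totally imaginary of degree $2N$, and let $S$ be a finite set of primes of $E$ not above $\ell$. Let $G_S$ be the Galois group of the maximal pro-$\ell$ extension of $E$ unramified outside $S$, and let $d$ be its minimal number of generators. Then $d$ is the $\ell$-rank of the ray class group modulo the product of the primes in $S$, and $G_S$ has a presentation on $d$ generators with at most $d+N$ relations \cite[Chapter 11]{Koch}.
\item[(c)] The field $F_0=\bQ(\sqrt2,\sqrt{3\cdot5\cdot7\cdot23\cdot29})$ has an infinite, totally real, unramified pro-$2$ extension \cite{Martinet}. Its root discriminant is $R=4\sqrt{70035}<1058.6$.
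\end{enumerate}

\begin{lemma}\label{lem:exponent}
Let $G$ be an infinite, finitely generated pro-$2$ group in which every open subgroup has finite abelianization. Then $G$ has a sequence of finite quotients $Q$ with $|Q|\to\infty$ and exponent $o(|Q|^{1/2})$.
\end{lemma}

\begin{proof}
Let $G=G_0\supset G_1\supset\cdots$ be the Frattini series, so that $G/G_i$ has exponent at most $2^i$. If $G_i$ needs at least three generators for all large $i$, then $|G/G_i|\gg8^i$ and we are done.

Otherwise $G$ has a neighborhood basis of open normal subgroups generated by two elements. It then has finite rank, and hence an open normal uniform subgroup $V$ \cite[Proposition 3.11 and Corollary 4.3]{DDMS}. A uniform group of dimension $1$ or $2$ has solvable Lie algebra and so has infinite abelianization. Thus $\dim V\geq3$. Now $G/V^{2^i}$ has order at least $8^i$ and exponent at most $[G:V]2^i$.
\end{proof}

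\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Fix a prime $q>29$ that is congruent to $1$ modulo $3$ and modulo each prime in the given set. Apply Lemma~\ref{lem:exponent} to the Galois group of the maximal totally real unramified pro-$2$ extension of $F_0$. We obtain totally real unramified extensions $F/F_0$ of absolute degree $N\to\infty$ in which every prime above $q$ has residue degree at most $f=o(\sqrt N)$.

Let $E=F(\sqrt{-3})$. The primes above $3$ have ramification index $2$ in $F_0$, so $E/F$ is unramified at all finite primes, and $\rd(E)=R$. Since $q$ is unramified in $F$, at least $N/f$ primes of $F$ lie above it. For large $N$ we may therefore choose $s=\lceil10\sqrt N\rceil$ of them. Each one splits in $E$. Let $S$ be the set of $2s$ primes of $E$ above them, and let $\fm$ be their product.

Let $\ell$ be an odd prime in the given set. Complex conjugation acts on $(\cO_E/\fm)^*\otimes\bF_\ell$, and its $(-1)$-eigenspace there has dimension $s$. Its $(-1)$-eigenspace on $\cO_E^*\otimes\bF_\ell$ has dimension at most $1$, because $\cO_F^*$ and the roots of unity generate a subgroup of index at most $2$ in $\cO_E^*$. So the quotient of $(\cO_E/\fm)^*$ by the image of $\cO_E^*$ has $\ell$-rank at least $s-1$. This quotient is a subgroup of the ray class group modulo $\fm$. In the notation of (b), we conclude that $d\geq s-1\geq9\sqrt N$.

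The inertia groups in $G_S$ are procyclic, since the ramification is tame. Let $\Gamma$ be the quotient of $G_S$ obtained by killing the $\ell^\text{th}$ power of an inertia generator at each prime of $S$. Then $\Gamma$ still needs $d$ generators, and for large $N$ the number of relations is at most
$$d+N+2s\leq3d+2+\frac{d^2}{81}<\frac{d^2}4.$$
So $\Gamma$ is infinite by (a). Its nontrivial inertia groups are finite and fall into finitely many conjugacy classes. Hence some open normal subgroup meets all of them trivially. The fixed field $K_\ell$ of this subgroup has an infinite unramified pro-$\ell$ extension.

Let $K$ be the compositum of $E$ and the fields $K_\ell$. An infinite unramified pro-$\ell$ extension remains so after a finite base change. So $K$ has an infinite $\ell$-class field tower for each odd $\ell$ in the set, and also for $\ell=2$ because $F_0\subset K$. Finally, $K/E$ is tamely ramified and unramified outside $S$, which gives
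$$\rd(K)\leq R\cdot|\cO_E/\fm|^{1/2N}\leq R\,q^{sf/N}.$$
Since $sf/N\to0$, this is less than $1059$ for large $N$.
\end{proof}

\section{Appendix: Admissible profiles}\label{sec:4}

This section constructs the profiles used in Section~\ref{sec:2}. The problem resembles a question of Erd\H{o}s and Graham on writing residues as sums of reciprocals of small integers, studied by Croot \cite{Croot} and Shparlinski \cite{Shparlinski}. The extra difficulty here is that convexity of $T$ confines each denominator to a short interval.

Throughout, $m$ is sufficiently large, and
$$\mu=\lceil\log_2m\rceil,\qquad\Lambda=\lceil\mu(\log\mu)^5\rceil.$$
A fraction with denominator prime to $m$ is regarded as an element of $\bZ/m\bZ$. At most $\mu$ primes divide $m$. So by the prime number theorem, for $Y\geq\Lambda^3$ each of the intervals $[0.9Y,Y]$ and $[Y,2Y)$ contains $\gg Y/\log Y$ primes that do not divide $m$.

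\subsection{Differences of reciprocals}

We first find a set of nearly equal integers whose reciprocals generate a large subgroup of $\bZ/m\bZ$ quickly.

\begin{lemma}\label{lem:reciprocals}
There are a positive integer $d\ll\log\Lambda$ and a set $\cS\subset[\Lambda^{14},8\Lambda^{14}]$ of integers prime to $m$ with the following properties. The ratio of any two elements of $\cS$ is less than $1+4\Lambda^{-3}$. Every multiple of $d$ in $\bZ/m\bZ$ is a sum of $O(\mu\Lambda^2\log^2\Lambda)$ differences $1/s-1/s'$ with $s,s'\in\cS$.
\end{lemma}

\begin{proof}
By the pigeonhole principle, some interval of length $\Lambda$ in $[\Lambda^4,2\Lambda^4)$ contains $\gg\Lambda/\log\Lambda$ primes not dividing $m$. Let $\cP$ be a set of $\mu$ of them.

Similarly, some interval of length $\Lambda^2$ in $[\Lambda^5,2\Lambda^5)$ contains $\gg\Lambda^2/\log\Lambda$ primes not dividing $m$. Among these, let $N_0$ and $N_1$ be a closest pair, and let $N_2$ be farthest from $N_0$. Then $d=|N_1-N_0|$ and $d'=|N_2-N_0|$ satisfy
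$$d\ll\log\Lambda\qquad\text{and}\qquad\frac{\Lambda^2}{\log\Lambda}\ll d'\leq\Lambda^2.$$
Set $N=N_0N_1N_2$ and
$$\cS=\{pN/N_i: p\in\cP,\ i=0,1,2\}.$$
These integers lie in the required interval, and their ratios are at most $(1+\Lambda^{-3})^2<1+4\Lambda^{-3}$.

For each $p\in\cP$, the differences $1/s-1/s'$ include $\pm d/(pN)$ and $\pm d'/(pN)$. Given an integer $z$, write $|z|=z_1+d'z_2$ with $0\leq z_1<d'$. Then $d|z|=z_1d+(dz_2)d'$, so $dz/(pN)$ is a sum of at most $d'+d|z|/d'$ differences.

Let $P$ be the product of the primes in $\cP$, so that $P\geq2^\mu\geq m$. Every residue modulo $m$ has the form $z/(PN)$ with $0\leq z<P$. By partial fractions,
$$\frac zP=\sum_{p\in\cP}\frac{z_p}p-z'\qquad\text{with }0\leq z_p<p\text{ and }0\leq z'<\mu.$$
Absorbing $z'$ into one of the terms, we get $z/P=\sum_pz_p/p$ with $\sum_p|z_p|\leq4\mu\Lambda^4$. Hence $dz/(PN)$ is a sum of at most
$$\mu d'+\frac{4\mu\Lambda^4d}{d'}\ll\mu\Lambda^2\log^2\Lambda$$
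differences.
\end{proof}

\subsection{A covering lemma}

Lemma~\ref{lem:reciprocals} uses the same difference many times, which a profile cannot do. The next lemma, in the spirit of the additive basis theorem of Alon, Linial, and Meshulam \cite{ALM}, removes the need for repetition. For a set $\Omega$, we write $\nu\Omega$ for its $\nu$-fold sumset.

\begin{lemma}\label{lem:cover}
Let $\Omega_1,\dots,\Omega_J$ be subsets of $\bZ/m\bZ$ with $\nu\Omega_j-\nu\Omega_j=\bZ/m\bZ$ for every $j$. If $J\geq2\lceil2\nu\log\mu\rceil$, then $\Omega_1+\cdots+\Omega_J=\bZ/m\bZ$.
\end{lemma}

\begin{proof}
The Pl\"unnecke--Ruzsa inequality \cite[Section 6.5]{TV} states that $|\Sigma+\Omega|\leq\lambda|\Sigma|$ implies $|\nu\Omega-\nu\Omega|\leq\lambda^{2\nu}|\Sigma|$. So for any nonempty $\Sigma\subseteq\bZ/m\bZ$ and any $j$,
$$\frac m{|\Sigma+\Omega_j|}\leq\Big(\frac m{|\Sigma|}\Big)^{1-1/(2\nu)}.$$
Start with $\Sigma=\{0\}$ and add $\lceil2\nu\log\mu\rceil$ of the sets $\Omega_j$. The resulting set $\Sigma'$ satisfies $m/|\Sigma'|<m^{1/\mu}\leq2$. The remaining $\Omega_j$ give a second set with more than $m/2$ elements, and the sum of two such sets is all of $\bZ/m\bZ$.
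\end{proof}

\subsection{Construction of the profile}

\begin{theorem}\label{thm:profiles}
For every sufficiently large $m$, there is an $m$-admissible profile $T$ with slope $n\leq\Lambda^3$ and $T(0)\leq8\Lambda^{20}$.
\end{theorem}

\begin{proof}
Let $X=\Lambda^3$, and let $\sigma_0<\sigma_1<\cdots<\sigma_J$ be the primes in $[0.9X,X]$ that do not divide $m$. Thus $J\gg X/\log\Lambda$. Write $g_j=\sigma_j-\sigma_{j-1}$. Take $\cS$ and $d$ from Lemma~\ref{lem:reciprocals}, and fix $s_1\in\cS$.

We attach a profile to each choice of $s_2,\dots,s_J\in\cS$ and $\delta_2,\dots,\delta_J\in\{0,1\}$. Set $T_j=\sigma_{j-1}\sigma_js_j$ for $1\leq j\leq J$, and define
$$y_1=1+\sum_{j=2}^J\delta_j,\qquad y_{j+1}=y_j+\sigma_{j+1}s_{j+1}-\sigma_{j-1}s_j\quad(1\leq j<J).$$
Since $\sigma_{j+1}/\sigma_{j-1}\geq1+4/X>s_j/s_{j+1}$, the integers $y_j$ are increasing. They also satisfy
\begin{equation}\label{eq:slopes}
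T_{j+1}-T_j=\sigma_j(y_{j+1}-y_j).
\end{equation}
Let $n=\sigma_J$ and $r=T_J-ny_J$. Let the list $u_1,\dots,u_n$ contain $y_1$ with multiplicity $\sigma_1$, and $y_j$ with multiplicity $g_j$ for $2\leq j\leq J$.

We check that $r\geq2$. We have $n/\sigma_1\leq10/9$, $T_J\leq2T_1$, and $y_1\leq X$. By (\ref{eq:slopes}), $y_J\leq y_1+(T_J-T_1)/\sigma_1$. Hence
$$r\geq T_J-\tfrac{10}9(T_J-T_1)-X^2\geq\tfrac89T_1-X^2\geq2.$$
So these data define a profile $T$. It is constant on $[0,y_1]$, has slope $\sigma_j$ immediately to the right of $y_j$, and satisfies $T(y_J)=T_J$. By (\ref{eq:slopes}), $T(y_j)=T_j$ for every $j$. In particular $n\leq\Lambda^3$ and $T(0)=T_1\leq8\Lambda^{20}$.

Integrating over each linear piece gives
\begin{align*}
I(T)&=\frac{y_1}{T_1^2}+\sum_{j=1}^{J-1}\frac1{\sigma_j}\Big(\frac1{T_j}-\frac1{T_{j+1}}\Big)+\frac1{\sigma_JT_J}\\
&=\frac1{T_1^2}+\frac1{\sigma_1T_1}+\sum_{j=2}^J\Big(\frac{\delta_j}{T_1^2}-\frac{g_j}{(\sigma_{j-1}\sigma_j)^2s_j}\Big).
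\end{align*}
All denominators here are prime to $m$, and the first two terms of the last line do not depend on our choices. So it suffices to show that $\Omega_2+\cdots+\Omega_J=\bZ/m\bZ$, where
$$\Omega_j=\Big\{\frac\delta{T_1^2}-\frac{g_j}{(\sigma_{j-1}\sigma_j)^2s}:\delta\in\{0,1\},\ s\in\cS\Big\}.$$

The gaps $g_j$ sum to at most $X$, so $g_j\ll\log\Lambda$ for at least half of the indices $2\leq j\leq J$. Consider such an index. By Lemma~\ref{lem:reciprocals}, every multiple of $g_jd$ in $\bZ/m\bZ$ is a sum of $O(\mu\Lambda^2\log^2\Lambda)$ elements of $\Omega_j-\Omega_j$. The set $\Omega_j-\Omega_j$ also contains the unit $1/T_1^2$, whose first $g_jd\ll\log^2\Lambda$ multiples represent every coset of the subgroup generated by $g_jd$. Hence $\nu\Omega_j-\nu\Omega_j=\bZ/m\bZ$ for a single $\nu\ll\mu\Lambda^2\log^2\Lambda$ that does not depend on $j$.

The number of these indices is $\gg\Lambda^3/\log\Lambda$, while
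$$\nu\log\mu\ll\mu\Lambda^2\log^3\Lambda\ll\frac{\Lambda^3}{\log^2\Lambda}.$$
So for large $m$, Lemma~\ref{lem:cover} shows that the corresponding sets $\Omega_j$ already sum to $\bZ/m\bZ$. Adding the remaining $\Omega_j$ does not change this. Thus some choice of the $s_j$ and $\delta_j$ gives $I(T)\equiv0\pmod m$.
\end{proof}

\end{document}
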